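\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{mathtools}
\usepackage{natbib}
\usepackage[letterpaper, margin=1in]{geometry}

\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\one}{{\mathbf{1}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cD}{{\mathcal{D}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cI}{{\mathcal{I}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cQ}{{\mathcal{Q}}}
\newcommand{\cR}{{\mathcal{R}}}
\newcommand{\cV}{{\mathcal{V}}}
\newcommand{\cW}{{\mathcal{W}}}
\DeclareMathOperator{\orb}{orb}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

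\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title{Tri-colored sum-free sets within a quasi-polynomial factor of the upper bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Triples $(a_i,b_i,c_i)$ in an abelian group form a tri-colored sum-free set when
$a_i+b_j+c_k$ vanishes exactly for $i=j=k$. The polynomial method shows that such a set in
$\F_2^n$ has at most $6\binom{n}{\floor*{n/3}}$ members. Previous constructions, which rely on
progression-free sets of Behrend type, miss this bound by a factor $2^{\Theta(\sqrt n)}$.
We reduce the gap to $2^{O(\log^2 n)}$ by constructing tri-colored sum-free sets of size
$\binom{n}{\floor*{n/3}} \cdot 2^{-O(\log^2 n)}$. The same improvement holds in
$(\Z/q\Z)^n$ for every fixed $q$.
\end{abstract}

\section{Introduction} \label{sec:intro}

The polynomial method of \citet*{clp} and \citet{eg} gave exponential savings in the upper
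bounds for progression-free subsets of $(\Z/4\Z)^n$ and $\F_p^n$. It is not known whether those
bounds have the right base. The situation is better for the following relaxation, to which the
method was extended by \citet{bccgnsu}.

\begin{definition}
Let $G$ be an abelian group. Triples $(a_1,b_1,c_1),\ldots,(a_m,b_m,c_m) \in G^3$ form a
\emph{tri-colored sum-free set} of size $m$ if $a_i+b_j+c_k$ is zero when $i=j=k$ and
non-zero otherwise. We write $m(G)$ for the largest size of such a set.
\end{definition}

Using a construction of \citet{fk} that goes back to \citet{cw}, \citet{kleinberg} showed that
for large $n$,
\begin{equation} \label{eq:old}
  \binom{n}{\floor*{n/3}} \cdot 2^{-\sqrt{16n/3}} \;<\; m(\F_2^n) \;\le\; 6 \binom{n}{\floor*{n/3}} .
\end{equation}
(His proof of the lower bound is written for $n$ divisible by 3; padding loses at most a constant
factor.) For an integer $q \ge 2$ put
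\[
  \theta_q = \min_{\rho>0} \, (1+\rho+\cdots+\rho^{q-1}) \, \rho^{-(q-1)/3},
\]
so that $\theta_2 = 3/2^{2/3}$ and $\binom{n}{\floor*{n/3}} = \Theta(\theta_2^n/\sqrt n)$.
\citet*{kss}, together with \citet{pebody}, proved that
$m((\Z/q\Z)^n) \ge \theta_q^n \, 2^{-O_q(\sqrt n)}$ for every $q$, and $\theta_q$ is the
correct base when $q$ is a prime power.

These constructions hash into a cyclic group of order $M = 2^{\Theta(n)}$ and pull back a
progression-free subset, so they lose a factor equal to the density of that subset. The constant
in \eqref{eq:old} comes from the sets of \citet{behrend} and \citet{elkin}. The denser sets of
\citet*{ehps} and \citet{er} lower it from $\sqrt{16/3} \approx 2.31$ to about $2.13$, which is
the best bound we know of. By the theorem of \citet{km}, no choice of progression-free set
can bring the loss below $2^{\Omega(n^{1/12})}$. In this note we show that a loss of this kind
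is not inherent in the problem. All logarithms are to base 2.

\begin{theorem} \label{thm:main}
For every fixed integer $q \ge 2$,
\[
  m\big((\Z/q\Z)^n\big) \;\ge\; \theta_q^n \cdot 2^{-O_q(\log^2 n)} .
\]
In particular, $m(\F_2^n) \ge \binom{n}{\floor*{n/3}} \cdot 2^{-O(\log^2 n)}$.
\end{theorem}

Behrend's construction in $t$ dimensions loses in two ways. It pays a constant factor in each
dimension to prevent carries, and it pays a factor polynomial in $t$ and in the side length to
select a sphere. Balancing the two forces $t \approx \sqrt n$. We introduce a small hypergraph,
the \emph{absorber}, which takes up the carry in one dimension at almost no cost. Given $t$
absorbers, we can impose $t$ congruences to a modulus of polynomial size while paying only for
the sphere. These congruences are then enough to manufacture $2t$ new absorbers from unused
coordinates, again at polynomial cost. After $O(\log n)$ doublings there are about
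$n/\log n$ absorbers, and one last hashing step finishes the construction.

Several ingredients are borrowed. The sphere is Behrend's, and the random hashing and the
grouping of coordinates by weight are those of \citet{cw}. The linear form that we use on the
matrix multiplication hypergraph comes from the degeneration of \citet{strassen}.
Section~\ref{sec:general} uses lists of compatible labels in the manner of \citet*{dwz}.
An auxiliary factor and a squared linear form also appear, for a different purpose, in the
recent work of OpenAI on matrix multiplication; see the exposition by \citet{li}. What is new
here is the absorber and the fact that it can reproduce itself.

\section{Upper Bound} \label{sec:ub}

We do not change the upper bound. For $q=2$ it is given in \eqref{eq:old}, and in general it
reads as follows.

\begin{theorem}[{\citealp[Theorem~4.14]{bccgnsu}}] \label{thm:ub}
If $q$ is a prime power, then $m((\Z/q\Z)^n) \le 3\,\theta_q^n$.
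\end{theorem}

Together with Theorem~\ref{thm:main}, this shows that for every prime power $q$,
\[
  \log m\big((\Z/q\Z)^n\big) = n \log \theta_q + O_q(\log^2 n),
\]
where the previous error term was $O_q(\sqrt n)$. We have not been able to decide whether the
error term can be lowered to $O_q(\log n)$, that is, whether the polynomial method is tight up
to a polynomial factor. Our construction has $\Theta(\log n)$ rounds and loses a polynomial
factor in each. In the other direction, the construction behind \eqref{eq:old} shows that even
the bound $m(\F_2^n) = o\big(\binom{n}{\floor*{n/3}}\big)$ would imply Roth's theorem.

\section{Lower Bound in Characteristic 2} \label{sec:lb}

The lemmas of this section will be reused in Section~\ref{sec:general}, so we fix an arbitrary
$q \ge 2$ and assume that $n$ is large. Write $[k] = \{0,\ldots,k-1\}$. Let $N = 3^r$ be the
least power of 3 with $N \ge n^3$, so $r = \Theta(\log n)$. The letter $t$ always denotes an
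integer with $1 \le t \le n$. An implied constant may depend on $q$ and on the implied constants
in the hypotheses of the statement at hand, but on nothing else.

The \emph{type} of a sequence is its empirical distribution, and $H$ denotes entropy. We use
the standard facts that sequences of length $j \le n$ over a fixed alphabet have $n^{O(1)}$
types, and that the number of sequences of a given type $\tau$ lies between
$n^{-O(1)} 2^{jH(\tau)}$ and $2^{jH(\tau)}$.

\subsection{Systems and reductions}

\begin{definition}
A \emph{system} $\cH$ consists of three finite vertex sets $A,B,C$, called its sides and regarded
as disjoint, and a set of edges $(a,b,c) \in A \times B \times C$. We put $|\cH| = |A|$.
An \emph{induced matching} is a set of pairwise disjoint edges whose vertices span no other edge.
We write $\nu(\cH)$ for the largest size of an induced matching and
$\delta(\cH) = \nu(\cH)/|\cH|$. A \emph{linear form} on $\cH$ is a map $h$ from the vertices to
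$\R^d$ such that $h(a)+h(b)+h(c)=0$ on every edge.
\end{definition}

The sides of the product $\cH \otimes \cH'$ are $A \times A'$, $B \times B'$, $C \times C'$, and
a triple is an edge if both of its components are. We write $\cH^k$ for the $k$-fold product, and
$\cI$ for the system with three vertices and one edge.

\begin{definition}
We write $\cH \to \cH'$ if
$\delta(\cH \otimes \cK) \ge n^{-O(1)} \, \delta(\cH' \otimes \cK)$ for every system $\cK$,
with an implied constant independent of $\cK$.
\end{definition}

An arrow remains valid when both ends are multiplied by the same system, and a chain of $k$
arrows loses a factor $n^{O(k)}$. The simplest arrows come from deleting vertices:
\begin{quote}
$(\ast)$\quad If an induced subsystem of $\cH$ is a disjoint union of $k$ copies of $\cH'$, and
$k|\cH'| \ge n^{-O(1)}|\cH|$, then $\cH \to \cH'$.
\end{quote}

We work with two families of systems. For $j$ divisible by 3, each side of $\cW_j$ is the set of
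vectors of weight $j/3$ in $\{0,1\}^j$, and the edges are the solutions of $a+b+c=\one$ over
$\Z$. For $j+j' \le n$, Stirling's formula and $(\ast)$ give
\begin{equation} \label{eq:split}
  \cW_{j+j'} \to \cW_j \otimes \cW_{j'} .
\end{equation}
Each side of the matrix multiplication system $\cM_K$ is $[K]^2$, and its edges are the triples
$((Z,X),(Y,Z),(X,Y))$. Note that $\cM_K \otimes \cM_{K'} \cong \cM_{KK'}$. We abbreviate
$\cM = \cM_3$ and $\cD = \cW_3$.

\subsection{The absorber}

The vertices of $\cD$ are unit vectors $e_0,e_1,e_2$, with indices modulo 3. Give the names
$x,y,z \in [3]$ to the vertices $e_x \in A$, $e_{y+1} \in B$, $e_{z+2} \in C$. The six edges then
come in two kinds, $(x,x,x)$ and $(x,x+1,x+2)$ modulo 3, and each vertex lies in one edge of each
kind. Define four functions on $[3]$ by the table
\[
  \begin{array}{c|rrrr}
      & \lambda_A & \lambda_B & \lambda_C & \mu \\ \hline
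    0 & -2 & 1 & 1 & -2 \\
    1 & 1 & 1 & -2 & -1 \\
    2 & 1 & -2 & 1 & -3
  \end{array}
\]
One checks that each of the six edges $(x,y,z)$ satisfies, over $\Z$,
\begin{equation} \label{eq:digits}
  \lambda_A(x) + \lambda_B(y) + \lambda_C(z) = 0, \qquad x + y + \mu(z) = \lambda_A(x).
\end{equation}

Identify each side of $\cD^r$ with $[N]$ by writing integers in base 3. For $x = \sum_i 3^i x_i$
put $\lambda_A(x) = \sum_i 3^i \lambda_A(x_i)$, and extend the other three functions in the same
way. Then \eqref{eq:digits} holds on every edge of $\cD^r$, and
$|\lambda_A|,|\lambda_B|,|\lambda_C| < N$ and $|\mu| < 2N$. We need two properties of the edges
$(x,y,z)$ of $\cD^r$.
\begin{enumerate}
\item[(D1)] An edge is determined by any one of its vertices and the integer $y-x$. Indeed,
$y-x$ modulo 3 reveals the kind of edge used in the lowest digit, and hence $x_0,y_0,z_0$.
Subtract $y_0-x_0$, divide by 3, and repeat.
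\item[(D2)] There are $N$ edges with $y=x$ and $N-1$ edges with $y=x+1$. Indeed, adding 1 to
an integer $x<N-1$ increases each digit by 0 or 1 modulo 3.
\end{enumerate}

\begin{definition}
The \emph{counter} $\cC$ has sides $A = B = [N] \times \{N,\ldots,N^2-N-1\}$ and
$C = [N] \times [N^2]$. Its edges are the triples
\[
  \big( (x,s),\ (y,s),\ (z,\, s+\lambda_A(x)) \big)
\]
where $(x,y,z)$ is an edge of $\cD^r$ and $N \le s < N^2-N$. The \emph{absorber} is
$\cR = \cM_N \otimes \cC$.
\end{definition}

\begin{lemma} \label{lem:absorber}
There is a linear form $J$ on $\cR$, with values in $\frac12\Z$ and $|J| = O(N^3)$, with the
following properties. The \emph{slack} $J(a)-J(b)$ of every edge $(a,b,c)$ is an integer.
Distinct edges with equal slack are disjoint. Every integer $e$ with $|e| \le n^2$ is the slack of
at least $(1-O(n^{-2}))\,|\cR|$ edges.
\end{lemma}

\begin{proof}
On the three sides, respectively, define
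\begin{align*}
  J(Z,X,x,s)  &= X + Z/2 + N(x + s/2) - N, \\
  J(Y,Z,y,s)  &= -Y - Z/2 + N(y + s/2), \\
  J(X,Y,z,s') &= Y - X + N(\mu(z) - s') + N.
\end{align*}
On an edge we have $s' = s+\lambda_A(x)$, so the three values sum to
$N(x+y+\mu(z)-\lambda_A(x))$, which is zero by \eqref{eq:digits}. The slack is
\[
  X+Y+Z - N(1+y-x).
\]
One vertex of the edge specifies two of $X,Y,Z$. The slack modulo $N$ then determines the third,
and the slack itself determines $y-x$. By (D1) this determines $(x,y,z)$, and hence also $s$ and
$s'$. So distinct edges with equal slack are disjoint.

Now let $|e| \le n^2$. There are $N^2$ triples $(X,Y,Z) \in [N]^3$ with
$X+Y+Z \equiv e \pmod N$, and each has $X+Y+Z-e \in \{0,N,2N,3N\}$. The value $0$ forces
$X,Y \le n^2$, and the value $3N$ forces $X,Y \ge N-n^2$. These cases account for
$O(n^4) = O(n^{-2})N^2$ triples. For every other triple, the slack equals $e$ exactly when $y-x$
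takes a prescribed value in $\{0,1\}$. By (D2) this happens for at least $(1-1/N)|\cC|$ edges of
$\cC$. Since $|\cR| = N^2|\cC|$, the lemma follows.
\end{proof}

An induced subsystem is obtained by deleting vertices. The next lemma shows that absorbers let
us delete \emph{edges}, namely all those that violate a linear congruence.

\begin{lemma} \label{lem:congruence}
Let $K = n^{O(1)}$ be a positive integer. Let $h$ be a $\Z^t$-valued linear form on a system
$\cP$, with $\|h\|_\infty \le n^2K/2$. Let $\cP[h]$ have the same vertices as $\cP$, but only
those edges $(a,b,c)$ for which $h(a) \equiv h(b) \pmod K$. Then
\[
  \cR^t \otimes \cP \to \cP[h].
\]
\end{lemma}

\begin{proof}
We may regard $h$ as a linear form on $\cP \otimes \cK$, and then
$(\cP \otimes \cK)[h] = \cP[h] \otimes \cK$. It is therefore enough to prove that
$\nu(\cR^t \otimes \cP) \ge n^{-O(1)} |\cR|^t \, \nu(\cP[h])$ for every $\cP$.

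Applying $J$ in each factor gives an $\R^t$-valued linear form on $\cR^t$, which we also call
$J$. Then $f = KJ-h$ is a linear form on $\cR^t \otimes \cP$. Call an edge
$(\alpha,\beta,\gamma)$ of this product \emph{balanced} if $f(\alpha)=f(\beta)$. Since slacks are
integers, every balanced edge projects to an edge of $\cP[h]$. The balanced edges that project to
a given edge $(a,b,c)$ of $\cP[h]$ are those whose $\cR^t$-component has the vector of slacks
$(h(a)-h(b))/K$. The entries of this vector are at most $n^2$ in absolute value. By
Lemma~\ref{lem:absorber} these edges are pairwise disjoint, and there are at least
$(1-O(n^{-2}))^t |\cR|^t \ge |\cR|^t/2$ of them.

Let $S$ be a largest induced matching of $\cP[h]$, and let $F$ be the set of all balanced edges
that project into $S$. The edges of $F$ are pairwise disjoint, and $|F| \ge |\cR|^t |S|/2$.
The number $4\|f(\alpha)\|_2^2$ is an integer of size $O(tK^2N^6) = n^{O(1)}$. Hence for some $R$,
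the set $F'$ of edges of $F$ with $\|f(\alpha)\|_2^2 = R$ has size at least $n^{-O(1)}|F|$.
On these edges we also have $\|f(\beta)\|_2^2 = R$ and $\|f(\gamma)\|_2^2 = 4R$.

Let $(\alpha,\beta,\gamma)$ be any edge spanned by the vertices of $F'$. Since
$f(\gamma) = -f(\alpha)-f(\beta)$,
\[
  \|f(\alpha)-f(\beta)\|_2^2
  = 2\|f(\alpha)\|_2^2 + 2\|f(\beta)\|_2^2 - \|f(\gamma)\|_2^2 = 0.
\]
The edge is therefore balanced. Its projection is an edge of $\cP[h]$ spanned by the vertices of
$S$, so it is a member of $S$. Thus the edge belongs to $F$, and hence to $F'$. This shows that
$F'$ is an induced matching.
\end{proof}

A single congruence to a large enough modulus produces several counters at once. This is what
allows the number of absorbers to grow.

\begin{lemma} \label{lem:copy}
We have $\cR^t \otimes \cM^{18rt} \otimes \cD^{6rt} \to \cR^{6t}$. Moreover, $\cR^6$ is an
induced subsystem of $\cM^{18r} \otimes \cD^{6r}$.
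\end{lemma}

\begin{proof}
Let $K = N^{12}$ and $\cQ = \cM_K \otimes (\cD^r)^6 \cong \cM^{12r} \otimes \cD^{6r}$. For a
vertex $x = (x^{(0)},\ldots,x^{(5)})$ on the first side of $(\cD^r)^6$, put
$\Lambda_A(x) = \sum_{i=0}^5 N^{2i} \lambda_A(x^{(i)})$, and define $\Lambda_B,\Lambda_C$
similarly. By \eqref{eq:digits}, the three functions
\[
  h(Z,X,x) = X-Z-\Lambda_A(x), \quad
  h(Y,Z,y) = Z-Y-\Lambda_B(y), \quad
  h(X,Y,z) = Y-X-\Lambda_C(z)
\]
constitute a linear form on $\cQ$, and $|h| \le 2K$.

For $w \in \Z/K\Z$, let $\cQ_w$ be the subsystem of $\cQ$ induced on the vertices at which $h$ is
congruent to $w$, $w$ and $-2w$ on the three sides, respectively. Since $K$ is odd, $\cQ[h]$ is the
disjoint union of the $K$ systems $\cQ_w$. A vertex of $\cQ_w$ is specified by $(x,Z)$, by $(y,Z)$
or by $(z,X-w)$, according to its side, where the second entry ranges over $\Z/K\Z$. On the first
side we have $X \equiv Z+w+\Lambda_A(x)$. If $(x,y,z)$ is an edge and the three vertices agree
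about $Z$ and $X$, then they also agree about $Y$, because $\Lambda_A+\Lambda_B+\Lambda_C=0$.
In these coordinates the edges of $\cQ_w$ are therefore
\[
  \big( (x,s),\ (y,s),\ (z,\, s+\Lambda_A(x)) \big), \qquad s \in \Z/K\Z,
\]
with $(x,y,z)$ an edge of $(\cD^r)^6$.

Write $s$ with six digits in base $N^2$. On the first two sides, keep only the vertices for which
every digit lies in $\{N,\ldots,N^2-N-1\}$. Adding $\Lambda_A(x)$ to such an $s$ causes no
carries, so what remains of $\cQ_w$ is exactly $\cC^6$. It has $(1-2/N)^6|\cQ_w|$ vertices on
the first side. Since $(1-2/N)^{6t} \ge 1/2$, Lemma~\ref{lem:congruence} and $(\ast)$ give
\[
  \cR^t \otimes \cQ^t \to \cQ[h]^t \to \cC^{6t}.
\]
Multiplying by $\cM^{6rt} \cong \cM_N^{6t}$ proves the first claim. The second holds because
$\cQ_0$, and hence $\cC^6$, is an induced subsystem of $\cQ$.
\end{proof}

\subsection{Hashing}

We next apply Lemma~\ref{lem:congruence} to a random linear form. This replaces the step in which
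earlier constructions use a progression-free set.

Let $\cP$ be a system and let $u$ map its vertices to $\Z^d$, where $d \le n$ and
$\|u\|_\infty = O(1)$. Assume that $u(a)+u(b)+u(c)$ has the same value $u_0$ on all edges. We call
$(u(a),u(b),u(c))$ the \emph{label} of the edge $(a,b,c)$.

\begin{lemma} \label{lem:hash}
Suppose that for each $\omega$ in a set $\Omega$ of labels we are given an induced subsystem
$\cB_\omega$ of $\cP$ isomorphic to a fixed system $\cB$, and let $\cB_\omega$ be empty for
$\omega \notin \Omega$. Suppose also that each vertex $v$ has a list $L(v)$ of at most
$\Delta = n^{O(t)}$ labels of edges through $v$, and that
\begin{enumerate}
\item[(i)] if $v \in \cB_\omega$ then $\omega \in L(v)$;
\item[(ii)] every edge with label $\omega$ that is not contained in $\cB_\omega$ has a vertex
$v \notin \cB_\omega$ with $\omega \in L(v)$;
\item[(iii)] $|\Omega| \, |\cB| \ge n^{-O(1)} \Delta \, |\cP|$.
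\end{enumerate}
Then $\cR^t \otimes \cP \to \cB$.
\end{lemma}

Condition (ii) is automatic when $L(v)$ contains the labels of all edges through $v$.

\begin{proof}
Choose a prime $K = n^{O(1)}$ with $K>n$ and $K^t \ge 6\Delta$, and then $t' \le t$ with
$6\Delta \le K^{t'} \le 6\Delta K$. Put $p = K^{-t'}$. Choose a matrix $Q \in [K]^{t' \times d}$
and a vector $w \in [K]^{t'}$ uniformly at random, and set
\[
  h(a) = Qu(a)+w, \qquad h(b) = Qu(b), \qquad h(c) = Q(u(c)-u_0)-w
\]
on the three sides. Padded with zeros, $h$ is a $\Z^t$-valued linear form with
$\|h\|_\infty = O(nK)$, so Lemma~\ref{lem:congruence} applies to it.

Say that a label $(u_1,u_2,u_3)$ \emph{survives} if $Q(u_1-u_2)+w \equiv 0 \pmod K$. This has
probability $p$, and the edges of $\cP[h]$ are the edges with surviving labels. Two distinct
labels that agree in one of their three components have different vectors $u_1-u_2$, because
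$u_1+u_2+u_3$ is fixed. These vectors have bounded entries, so they remain different modulo $K$.
Hence the two labels survive independently. In particular, this applies to any two labels on the
same list.

Call a vertex $v$ \emph{good for $\omega$} if $v \in \cB_\omega$ and $\omega$ is the only
surviving label in $L(v)$. A vertex is good for at most one label. Consider an edge of $\cP[h]$,
with label $\omega$, each of whose vertices is good for some label. Any of its vertices that has
$\omega$ on its list must be good for $\omega$, and so lies in $\cB_\omega$. By (ii) the whole edge
lies in $\cB_\omega$, and by (i) all three vertices are good for $\omega$.

Now fix $\cK$, and fix a largest induced matching in each $\cB_\omega \otimes \cK$. By (i), all
edges of $\cB_\omega$ have label $\omega$. From the matching belonging to $\omega$, retain the edges
whose three $\cP$-components are good for $\omega$. By the preceding paragraph, the retained edges
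together form an induced matching of $\cP[h] \otimes \cK$. Each edge is retained with probability
at least $p(1-3p\Delta) \ge p/2$. So for some choice of $h$,
\[
  \nu(\cP[h] \otimes \cK) \ge \frac{|\Omega|}{12 \Delta K} \, \nu(\cB \otimes \cK).
\]
By (iii) this gives $\delta(\cP[h] \otimes \cK) \ge n^{-O(1)} \delta(\cB \otimes \cK)$, and
Lemma~\ref{lem:congruence} completes the proof.
\end{proof}

Call a system \emph{regular of length $\ell$} if each side is a subset of $[q]^\ell$, all edges
have the same sum $a+b+c \in \Z^\ell$, and all vertices on all three sides have the same positive
degree. The system $\cW_j$ is regular of length $j$. A product of regular systems is regular, and
the lengths add.

\begin{corollary} \label{cor:finish}
If $\cP$ is regular of length $\ell \le n$ and $\ell = O(t \log n)$, then
$\cR^t \otimes \cP \to \cI$. In particular $\cR^t \to \cI$.
\end{corollary}

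\begin{proof}
Take $u(v)=v$, so that labels are edges. Let $\Omega$ be the set of all edges, let $\cB_\omega$
be the single edge $\omega$, and let $L(v)$ be the set of edges through $v$. The common degree
$\Delta$ is at most $q^\ell = n^{O(t)}$, and $|\Omega| = \Delta|\cP|$.
\end{proof}

The second application supplies the factors that Lemma~\ref{lem:copy} consumes.

\begin{lemma} \label{lem:sort}
If $243rt \le n$, then $\cR^t \otimes \cW_{243rt} \to \cM^{18rt} \otimes \cD^{18rt}$. Moreover,
the system on the right is an induced subsystem of $\cW_{243rt}$.
\end{lemma}

\begin{proof}
Put $k = 3rt$ and divide the $81k$ coordinates into $27k$ groups of three. Let
$u(v) \in [4]^{27k}$ record the weight of $v$ in each group. Let $\cP$ be the subsystem of
$\cW_{81k}$ induced on the vectors $v$ for which $u(v)$ has type $(8,12,6,1)/27$. This is the
distribution of the weight of three independent bits of mean $1/3$. A vector of $81k$ such bits
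therefore has $u(v)$ of this type with probability at least $n^{-O(1)}$. All vectors of weight
$27k$ are equally likely, so $|\cP| \ge n^{-O(1)}|\cW_{81k}|$, and $\cW_{81k} \to \cP$ by $(\ast)$.

A label is a sequence of $27k$ triples $(i,j,l)$ with $i+j+l=3$. Let $\Omega$ be the set of labels
of type
\[
  \xi(i,j,l) = \frac{1}{27} \cdot \frac{3!}{i!\,j!\,l!},
\]
whose three marginals are $(8,12,6,1)/27$. For $\omega \in \Omega$, let $\cB_\omega$ be induced on
the vertices at which $u$ equals the corresponding component of $\omega$. This system is a product
over the groups. The $3k$ groups whose triple is a permutation of $(3,0,0)$ contribute $\cI$.
The $6k$ groups with triple $(1,1,1)$ contribute $\cD$. In a group whose triple is a permutation
of $(2,1,0)$, one side has a single vertex and the other two sides must agree on an element of
$[3]$. There are $6k$ such groups for each choice of the exceptional side, and together they
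contribute $\cM^{6k}$. Hence $\cB_\omega \cong \cB = \cM^{6k} \otimes \cD^{6k}$.

Let $L(v)$ consist of the labels of all edges through $v$, so that (i) and (ii) hold. Let $U$ be
the number of values taken by $u$ on one side of $\cP$. Then $|\cP| = 3^{18k}U = U|\cB|$. By
symmetry, each of these values is the corresponding component of the same number
$\Delta \le 4^{27k} = n^{O(t)}$ of labels, and there are $\Delta U$ labels in all. The type $\xi'$
of any label has the same marginals as $\xi$, and $\log \xi$ is a sum of functions of $i$, of $j$
and of $l$. Gibbs' inequality gives
\[
  H(\xi') \le -\sum \xi' \log \xi = -\sum \xi \log \xi = H(\xi).
\]
Summing over types, we get $\Delta U \le n^{O(1)}|\Omega|$, which is (iii). Now apply
Lemma~\ref{lem:hash}.
\end{proof}

\subsection{The iteration}

\begin{proposition} \label{prop:iterate}
Suppose that for every $\ell \le n$ divisible by $12$ there is a regular system $\cV_\ell$ of length
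$\ell$ with the following properties.
\begin{enumerate}
\item[(a)] Every vertex has coordinate sum $(q-1)\ell/3$, the edges are all the triples of vertices
with $a+b+c = (q-1)\one$, and $|\cV_\ell| \ge n^{-O(1)}\theta_q^\ell$.
\item[(b)] There is a constant $c_0$, divisible by $12$, such that whenever $\ell = c_0rt \le n$,
the system $\cV_\ell$ contains $\cW_{243rt}$ as an induced subsystem and
\[
  \cR^t \otimes \cV_\ell \to \cW_{243rt} \otimes \cL
\]
for some regular system $\cL$ of length at most $\ell - 243rt$.
\end{enumerate}
Then Theorem~\ref{thm:main} holds for $q$.
\end{proposition}

\begin{proof}
Let $n' = 12\floor*{n/12}$, and let $g$ be the largest integer with $c_0r(2^g-1) \le n'$. Then
$g = O(\log n)$, $3 \cdot 2^g \le n$ and $n = O(2^g \log n)$. Put $\ell_i = c_0r2^i$ for
$0 \le i < g$, let $\ell_g = n' - \sum_{i<g}\ell_i$, and define
\[
  \cV = \cV_{\ell_0} \otimes \cV_{\ell_1} \otimes \cdots \otimes \cV_{\ell_g}.
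\]
By (a), $|\cV| \ge \theta_q^n \, n^{-O(\log n)}$.

The first factor provides the initial absorbers. By (b) and Lemmas~\ref{lem:sort}
and~\ref{lem:copy} with $t=1$, it contains $\cR^6$ as an induced subsystem. (An unwanted factor is
removed by restricting it to one edge.) Since $|\cV_{\ell_0}| = n^{O(1)}$, we get
$\cV_{\ell_0} \to \cR^6$ from $(\ast)$.

For $1 \le i < g$ put $t = 2^i$. We use $t$ absorbers for each of (b), Lemma~\ref{lem:sort} and
Lemma~\ref{lem:copy}, in that order:
\begin{align*}
  \cR^{3t} \otimes \cV_{\ell_i}
  &\to \cR^{2t} \otimes \cW_{243rt} \otimes \cL \\
  &\to \cR^{t} \otimes \cM^{18rt} \otimes \cD^{18rt} \otimes \cL \\
  &\to \cR^{6t} \otimes \cD^{12rt} \otimes \cL .
\end{align*}
The number of absorbers has doubled, and the leftover $\cD^{12rt} \otimes \cL$ is regular of length
at most $\ell_i$. After round $g-1$ we have $\cR^{3 \cdot 2^g} \otimes \cP$, where $\cP$ is the
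product of $\cV_{\ell_g}$ and all the leftovers. This $\cP$ is regular of length at most $n$, so
Corollary~\ref{cor:finish} gives $\cR^{3 \cdot 2^g} \otimes \cP \to \cI$.

We have joined $\cV$ to $\cI$ by $O(\log n)$ arrows whose implied constants do not depend on the
round. Hence $\delta(\cV) \ge n^{-O(\log n)}$, and $\cV$ has an induced matching
$\{(a_i,b_i,c_i)\}$ of size at least $\theta_q^n \, n^{-O(\log n)}$.

Suppose that $a_i+b_j+c_k \equiv (q-1)\one \pmod q$. As an integer vector, the left side has all
entries at least $q-1$. By (a) its entries sum to $(q-1)n'$, so they all equal $q-1$. Thus
$(a_i,b_j,c_k)$ is an edge of $\cV$, which forces $i=j=k$. The triples $(a_i,b_i,c_i+\one)$
therefore form a tri-colored sum-free set in $(\Z/q\Z)^{n'}$, which is a subgroup of $(\Z/q\Z)^n$.
\end{proof}

For $q=2$, take $\cV_\ell = \cW_\ell$ and $c_0 = 252$. Property (a) holds by Stirling's formula.
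Property (b) holds with $\cL = \cW_{9rt}$, by \eqref{eq:split} and the arrow $\cR^t \to \cI$. This
proves Theorem~\ref{thm:main} in characteristic 2.

\section{Lower Bound for General Moduli} \label{sec:general}

It remains to construct the systems $\cV_\ell$ of Proposition~\ref{prop:iterate} for $q \ge 3$. We
will hash in a way that leaves a binary choice unresolved in a constant fraction of the positions.
The starting point is the following theorem of \citet{pebody}, in the form used by
\citet[Section~3]{kss}.

\begin{theorem} \label{thm:pebody}
There is a probability distribution $\pi$ on $\{(x,y,z) \in [q]^3 : x+y+z=q-1\}$, invariant under
permutations of the three coordinates, whose marginal $\psi$ gives positive mass to every element
of $[q]$ and has entropy $\log \theta_q$.
\end{theorem}

Since $\psi(q-1)$ and $\psi(q-2)$ are positive, $\pi$ gives positive mass to every permutation of
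$(q-1,0,0)$ and of $(q-2,1,0)$.

We treat four coordinates as one letter $x = (x_0,x_1,x_2,x_3) \in [q]^4$. Let $E$ be the set of
triples of letters with $a+b+c=(q-1)\one$. The linear map
\[
  u(x) = \big(x_0-(q-1)x_1,\ x_2-x_1,\ x_3-x_1\big)
\]
assigns a label $\omega = (u(a),u(b),u(c))$ to each member of $E$. Its kernel on $\Z^4$ is generated
by $\kappa = (q-1,1,1,1)$. Put
\[
  a^* = (0,q-2,0,0), \qquad b^* = (0,0,q-2,0), \qquad c^* = (0,0,0,q-2),
\]
and let $\omega^* = (u(a^*),u(b^*),u(c^*))$. The members of $E$ with label $\omega^*$ are exactly
the three \emph{special} triples
\[
  (a^*+\kappa,\,b^*,\,c^*), \qquad (a^*,\,b^*+\kappa,\,c^*), \qquad (a^*,\,b^*,\,c^*+\kappa).
\]
Each of them has positive mass under $\pi^{\otimes 4}$. Finally, write $x' = (x_0,x_3,x_1,x_2)$ and
define a permutation of $E$ by $\sigma(a,b,c) = (c',a',b')$. It has order 3, preserves the partition
of $E$ by labels, and permutes the special triples cyclically.

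Let $\Pi$ be the polytope of distributions on $E$ whose three marginals all equal
$\psi^{\otimes 4}$. It contains $\pi^{\otimes 4}$. For a distribution $\tau$ on $E$ define
\[
  \Phi(\tau) = H_\tau(\omega \mid a) + H_\tau(\omega \mid b) + H_\tau(\omega \mid c).
\]
This function is concave, and both it and $\Pi$ are invariant under $\sigma$. Hence it has a
$\sigma$-invariant maximizer $\tau^*$ on $\Pi$.

We claim that $\tau^*$ gives positive mass $\eta$ to the label $\omega^*$. On $\Pi$, the function
$\Phi$ differs by a constant from $H(\omega,a)+H(\omega,b)+H(\omega,c)$. If $\eta$ were zero,
replace $\tau^*$ by $(1-\varepsilon)\tau^* + \varepsilon\pi^{\otimes 4}$. In these three entropies,
the terms of outcomes that already had positive probability change by $O(\varepsilon)$. The other
terms do not decrease, and those with $\omega=\omega^*$ increase by a positive multiple of
$\varepsilon\log(1/\varepsilon)$. For small $\varepsilon$ this contradicts maximality.

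Let $\cV_0 = \cI$, and now let $\ell = 4j \le n$ with $j$ a positive multiple of 3. Round every
entry of $j\tau^*$ down to a multiple of 3, and share the remainder equally among the three special
triples. Dividing by $j$ gives a $\sigma$-invariant type $\tau_j$ within $O(1/j)$ of $\tau^*$.
Define the sides of $\cV_\ell$ to be the sets of sequences of $j$ letters whose types are the three
marginals of $\tau_j$. The edges are all the triples with sum $(q-1)\one$.

\begin{lemma} \label{lem:supply}
The systems $\cV_\ell$ satisfy the hypotheses of Proposition~\ref{prop:iterate}.
\end{lemma}

\begin{proof}
The symmetric group on the $j$ positions acts transitively on each side, $\sigma$ permutes the
sides cyclically, and there is an edge of type $\tau_j$. So $\cV_\ell$ is regular, and all its
vertices have the same coordinate sum, which must be $(q-1)\ell/3$. We will use the fact that moving
a distribution on a fixed set by $O(1/j)$ changes its entropy by $O((\log j)/j)$. It gives
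$|\cV_\ell| \ge n^{-O(1)} 2^{4jH(\psi)} = n^{-O(1)}\theta_q^\ell$, which proves (a).

To prove (b), choose a multiple $c_0$ of 12 with $c_0\eta/4 \ge 252$, and let $\ell = c_0rt$. We
apply Lemma~\ref{lem:hash} to $\cV_\ell$, with $u$ acting on each letter. Let $\Omega$ be the set
of labels of edges of type $\tau_j$. For $\omega \in \Omega$, let $\cB_\omega$ be induced on the
vertices of the edges that have type $\tau_j$ and label $\omega$. Permuting positions shows that
all these systems are isomorphic to one system $\cB$.

If $\omega$ is the label of an edge through $v$, let $\orb(v,\omega)$ be the size of the orbit of
$\omega$ under the permutations of positions that fix $v$. This is the number of sequences that have
the same joint type with $v$ as $\omega$ has. For an edge $(a,b,c)$ of type $\tau$ and label $\omega$,
the number $\orb(a,\omega)$ is therefore within a factor $n^{O(1)}$ of
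$2^{jH_\tau(\omega \mid a)}$, and likewise for $b$ and $c$. When $\tau = \tau_j$, all three orbit
sizes have a common value $D$, by $\sigma$-invariance. Each vertex lies in exactly $D$ of the
systems $\cB_\omega$, so
\begin{equation} \label{eq:count}
  |\Omega|\,|\cB| = D\,|\cV_\ell| .
\end{equation}

The type $\tau$ of any edge has marginals within $O(1/j)$ of $\psi^{\otimes 4}$. By the error bound
of \citet{hoffman}, a point that violates the constraints defining a fixed non-empty polytope by at
most $\varepsilon$ lies within $O(\varepsilon)$ of that polytope. So $\tau$ is within $O(1/j)$ of
$\Pi$, and
\[
  \Phi(\tau) \le \Phi(\tau^*) + O((\log j)/j) \le \Phi(\tau_j) + O((\log j)/j).
\]
Consequently there is a constant $c_1 \ge 0$ such that every edge $(a,b,c)$, with label $\omega$,
satisfies
\begin{equation} \label{eq:orbits}
  \orb(a,\omega)\,\orb(b,\omega)\,\orb(c,\omega) \le n^{c_1} D^3 .
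\end{equation}

Let $L(v)$ consist of the labels $\omega$ of edges through $v$ for which
$\orb(v,\omega) \le n^{c_1}D$. There are $n^{O(1)}$ orbits, so the lists have size at most
$\Delta = n^{O(1)}D$, and $\Delta = n^{O(t)}$ because $D = 2^{O(j)}$. Condition (i) of
Lemma~\ref{lem:hash} holds because $\orb(v,\omega)=D$ for $v \in \cB_\omega$, and (iii) follows from
\eqref{eq:count}. For (ii), take an edge with label $\omega$ that is not contained in $\cB_\omega$.
Its vertices inside $\cB_\omega$ contribute a factor $D$ each to the left side of \eqref{eq:orbits}.
It has at least one vertex outside $\cB_\omega$. If none of those had $\omega$ on its list, each
would contribute more than $n^{c_1}D$, contradicting \eqref{eq:orbits}. We conclude that
$\cR^t \otimes \cV_\ell \to \cB$.

It remains to identify $\cB$. A vertex lies in $\cB_\omega$ exactly when it has a prescribed number
of each letter on each set of positions where $\omega$ is constant. So $\cB_\omega$ is a product over
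these sets. The number $j'$ of positions where $\omega$ equals $\omega^*$ is divisible by 3, and
\[
  j' \ge \eta j - 9 \ge 252rt - 9 \ge 243rt .
\]
On these positions a vertex of the first side has $j'/3$ letters $a^*+\kappa$ and $2j'/3$ letters
$a^*$, and similarly on the other two sides. Three such vertices form an edge when exactly one of them
uses $\kappa$ in each position. This factor is therefore $\cW_{j'}$. Let $\cL_0$ be the product of
the other factors. It has an edge, its automorphisms act transitively on each side, and its sides
have equal size by $\sigma$-invariance. Hence it is regular of length $4(j-j')$. By \eqref{eq:split},
\[
  \cB \cong \cW_{j'} \otimes \cL_0 \to \cW_{243rt} \otimes \cL,
  \qquad \text{where } \cL = \cW_{j'-243rt} \otimes \cL_0 .
\]
The system $\cL$ is regular of length at most $\ell - 243rt$. Restricting it to one edge exhibits
$\cW_{243rt}$ as an induced subsystem of $\cV_\ell$. This proves (b).
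\end{proof}

Lemma~\ref{lem:supply} and Proposition~\ref{prop:iterate} together prove Theorem~\ref{thm:main}
for every $q$.

\end{document}
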